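# Optimal Treewidth Covers and Subexponential Linear-Time Algorithms for Weighted Problems in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bentert, Fomin, and Golovach recently gave a framework that solves weighted problems with solutions of size $k$ on planar graphs in $2^{\tilde O(\sqrt k)}n^{2.49}$ time. Marx, Pilipczuk, and Pilipczuk obtained randomized $2^{\tilde O(\sqrt k)}n^{O(1)}$-time algorithms for all graphs that exclude a fixed minor. We show that each such graph has a family of $2^{O(\sqrt k)}$ induced subgraphs of treewidth $O(\sqrt k)$ such that every set of $k$ vertices, connected or not, lies in one of them. Both bounds are optimal. For planar graphs, we compute the family deterministically in $2^{O(\sqrt k)}n$ time. For other excluded minors, our algorithm loses a factor polylogarithmic in $n$.

This yields deterministic $2^{O(\sqrt k)}n$-time algorithms on planar graphs for Densest $k$-Subgraph, Weighted Partial Vertex Cover, Maximum-Weight Induced Forest, and weighted Directed $k$-Path, among others. It also yields subexponential parameterized algorithms for counting patterns in minor-free graphs.

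## 1 Introduction

Many parameterized problems become solvable in subexponential time when the input is planar. For problems covered by bidimensionality [DFHT05], a large grid minor decides the instance, and otherwise the treewidth is $O(\sqrt k)$. This typically gives a running time of $2^{O(\sqrt k)}n^{O(1)}$. The argument breaks down once the graph has weights or arc directions.

Fomin et al. [FLM+22] introduced *treewidth pattern covering* for such problems. In an apex-minor-free graph, they sample an induced subgraph of treewidth $O(\sqrt k\log k)$ that contains any fixed *connected* $k$-vertex set with probability $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$. Nederlof [Ned20] handled disconnected patterns and counting in planar graphs. His separators may be large, but they meet the solution in few vertices.

Two recent papers build on Nederlof's idea. Bentert, Fomin, and Golovach [BFG26] turned it into a deterministic framework for weighted problems on planar graphs, with a typical running time of $2^{\tilde O(\sqrt k)}n^{2.49}$. Marx, Pilipczuk, and Pilipczuk [MPP26] treated all graphs that exclude a fixed minor. They sample an induced subgraph with a tree decomposition of width $O(k\log k)$. With probability $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$, a fixed $k$-vertex set lies in this subgraph and has $O(\sqrt k\log^2k)$ vertices in each bag. They leave counting for future work.

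All of these methods lose logarithmic factors in the exponent and a polynomial factor in $n$. For arbitrary disconnected solutions, none of them reduces the problem to graphs of treewidth $\tilde O(\sqrt k)$. We therefore ask:

> Can all $k$-vertex sets of a planar graph be covered by $2^{O(\sqrt k)}$ induced subgraphs of treewidth $O(\sqrt k)$, and can these be found in time linear in $n$?

We answer both parts affirmatively.

### 1.1 Our Results

Throughout, $h\ge5$ is fixed and hidden constants may depend on $h$. Our main result gives the whole trade-off between treewidth $\sqrt k$ and the treewidth $k$ of Baker's technique [Bak94].

**Theorem 1.** *Let $G$ be a $K_h$-minor-free graph with $n$ vertices, and let $k,t$ be positive integers with $\sqrt k\le t\le k$. There is a list $\mathcal A$ of $2^{O(k/t)}k^{O(1)}$ vertex sets such that*

1. *$G[A]$ has treewidth $O(t)$ for every $A\in\mathcal A$, and*
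2. *every set of at most $k$ vertices is contained in at least a $2^{-O(k/t)}$ fraction of the members of $\mathcal A$.*

*If $G$ is planar, then $\mathcal A$ and the tree decompositions can be computed deterministically in $2^{O(k/t)}k^{O(1)}n$ time. In general, such a list of length $2^{O(k/t)}k^{O(1)}\log n$ can be computed deterministically in $2^{O(k/t)}k^{O(1)}n\log^{O(1)}n$ time.*

Already in grids, the treewidth cannot be $o(\sqrt k)$ and the exponent $k/t$ cannot be improved for any $t$ (Proposition 1). For $t=\lceil\sqrt k\rceil$, a random member of $\mathcal A$ compares with earlier work as follows.

| | graphs | patterns | width | success probability |
|---|---|---|---|---|
| [FLM+22] | apex-minor-free | connected | $O(\sqrt k\log k)$ | $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$ |
| [MPP26] | minor-free | all | $O(k\log k)$, with $O(\sqrt k\log^2k)$ pattern vertices per bag | $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$ |
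| Theorem 1 | minor-free | all | $O(\sqrt k)$ | $2^{-O(\sqrt k)}$ |

To apply Theorem 1, one only needs an ordinary algorithm for graphs of small treewidth. This replaces the request variants and the four requirements of [BFG26]. In this way we improve every running time in [BFG26, Theorem 1].

**Theorem 2.** *On planar graphs, the following problems can be solved deterministically in the stated time, where $k$ is the size of the solution or model.*

- *In $2^{O(\sqrt k)}n$ time: $k$-Subgraph Scoring, Densest $k$-Subgraph, Weighted Partial Vertex Cover, Maximum-Weight Induced Matching, Maximum-Weight Induced Forest, and weighted Directed $k$-Path and $k$-Cycle.*
- *In $2^{O(\sqrt k\log k)}n$ time: Steiner Partition.*
- *In $2^{O(k/\log k)}n$ time: Minimum-Weight Rooted Simple Minor, Maximum-Weight Rooted Parallel Induced Minor, Minimum-Weight Subgraph Isomorphism, and Maximum-Weight Induced Subgraph Isomorphism. For connected patterns of bounded degree, the time is $2^{O(\sqrt k\log k)}n$.*

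*On $K_h$-minor-free graphs, the same bounds hold with $n\log^{O(1)}n$ in place of $n$.*

Although the members of $\mathcal A$ overlap, they can also be used for exact counting.

**Theorem 3.** *Independent sets, matchings, and induced matchings of size $k$ can be counted deterministically in $2^{O(\sqrt k)}n$ time in planar graphs and in $2^{O(\sqrt k)}n^{1+o(1)}$ time in $K_h$-minor-free graphs.*

Our optimality claim concerns the covers and is unconditional. We do not claim that the running times are optimal. The customary argument for that uses the Exponential Time Hypothesis, whose refutation has been announced [Ope26].

### 1.2 Our Methods

Consider a grid with randomly shifted coordinates. Give a vertex *level* $j$ if $2^j$ is the largest power of two that divides one of its coordinates, and give it weight $2^{-j}$. A fixed vertex has level at least $j$ with probability $O(2^{-j})$. Moreover, cutting the grid recursively into four squares gives a tree decomposition in which every bag has constant weight.

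We call such an assignment of levels a *grading*, and we show that every minor-free graph has a random grading with these two properties. Levels can be seen as a refinement of Nederlof's heavy, light, and discarded vertices.

Gradings lead to covers. A bag has only $O(\sqrt k)$ vertices of level at most $\log\sqrt k$, so we can keep all vertices of these levels. A solution has only $O(\sqrt k/2^i)$ vertices that lie $i$ levels higher, in expectation. We color the higher vertices so that no bag repeats a color, and we guess the colors used by the solution. The geometric decay leaves only $2^{O(\sqrt k)}$ guesses.

To build a grading, we use a random balanced separator whose vector $z$ of vertex probabilities has constant Euclidean norm. Its existence is the minimax dual of separator theorems with $\ell_2$-bounded cost. These are due to Djidjev [Dji00] for planar graphs. For minor-free graphs, see Biswal, Lee, and Rao [BLR10] and the weighted treewidth bound of Marx, Pilipczuk, and Węgrzycki [MPW26], who also announce forthcoming algorithmic applications. We need a fast deterministic version, which we prove with the reweighting method of Bonnet et al. [BKL+25] and of Le and Spalding-Jamieson [LS26].

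If each separator vertex $v$ gets weight $z(v)$, then the separator has constant expected weight. However, a vertex takes part in $\log n$ recursive calls, and its probabilities add up. Our main idea is to let every vertex carry a tentative weight that at least *doubles* in each call. We can afford this because the separator also splits the squared tentative weights evenly. The probability that $v$ enters a separator while its weight is below $2^{-j}$ is then bounded by a geometric series with sum $O(2^{-j})$.

Multiplicative weights turn the random grading into a short deterministic list. To remove the remaining factors of $\log n$, we first cut the graph into pieces with $2^{k^{O(1)}}$ vertices that are glued along sets of constant size.

## 2 Preliminaries

We write $[m]=\{1,\dots,m\}$ and assume $n\ge2$. Logarithms are binary, and $\|\cdot\|$ is the Euclidean norm. For a numerical function $f$ and a set $S$, let $f(S)=\sum_{v\in S}f(v)$. The set $N(S)$ consists of the vertices outside $S$ with a neighbor in $S$. Lists may contain repetitions. We use the word RAM, where arithmetic on input weights takes constant time. A directed graph is planar or minor-free if its underlying simple graph is. Recall that $K_h$-minor-free graphs have $O(n)$ edges.

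Tree decompositions are rooted. They have $O(n)$ nodes, since a bag that is contained in its parent can be merged into it. For dynamic programming, we use *nice* tree decompositions with an empty root bag and with introduce-vertex, introduce-edge, forget, and join nodes [CFK+15]. A decomposition of width $t$ can be made nice in $t^{O(1)}n$ time.

The **quotient** of a vertex partition has the parts as vertices, and two parts are adjacent if an edge joins them. An **elimination forest** of $G$ is a rooted forest on $V(G)$ in which every edge of $G$ joins a vertex to one of its ancestors. We also require that each vertex together with its descendants induces a connected subgraph of $G$. The depth is the largest number of vertices on a root-leaf path.

### 2.1 Problem Definitions

All problems in Theorem 2 are special cases of the following two. The reductions are given in Section 4.

> **Constrained $k$-Subgraph**
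>
> **Input:** A directed graph $G=(V,E)$, positive integer vertex costs $c$, weights $w\colon V\cup E\to\mathbb R$, an integer $k\ge1$, a set $\Lambda\subseteq\{0,1,2\}^2$, and a subset of the properties *induced*, *connected*, and *acyclic*.
>
> **Task:** Find a maximum-weight subgraph $F$ with $c(V(F))=k$ that has the selected properties and satisfies $(\min(2,\deg_F^-(v)),\min(2,\deg^+_F(v)))\in\Lambda$ for all $v\in V(F)$.

Here, *connected* and *acyclic* refer to the underlying undirected multigraph.

For the second problem, let $H$ be a multigraph, possibly with loops. We call its vertices *nodes*. Each node $u$ has a possibly empty set $\eta(u)\subseteq V(G)$ of *roots*. A **model** of $H$ is a subgraph $F$ of $G$ together with a spanning forest of $F$ that has one tree for each node $u$. This tree must contain $\eta(u)$, and contracting the forest must turn $F$ into exactly $H$, including loops and multiplicities.

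> **Optimal Model**
>
> **Input:** A graph $G$ with real vertex and edge weights, a multigraph $H$, root sets $\eta$, and an integer $k$.
>
> **Task:** Find a model of $H$ with at most $k$ vertices and minimum (or maximum) weight, optionally subject to $F$ being induced.

### 2.2 Gradings

Let $q=2^J$ for an integer $J\ge1$.

**Definition 1.** A **$(q,C)$-grading** of $G$ consists of a **level** $\lambda(v)\in\{0,\dots,J\}$ for every vertex $v$ and a tree decomposition of the subgraph induced by the vertices of level less than $J$. Vertices of level $J$ are **discarded** and have weight $0$. Every other vertex $v$ has **weight** $2^{-\lambda(v)}$, and each bag must have total weight at most $C$.

A list of gradings is **$C$-spread** if, for every vertex $v$ and every $j\in[J]$, at most a $C2^{-j}$ fraction of its members have $\lambda(v)\ge j$.

### 2.3 Results Used in our Algorithm

Let $\Delta$ be a positive integer. A **$\Delta$-chop** with offset $\sigma\in\{0,\dots,\Delta-1\}$ chooses a root in each component and computes the distance $d(v)$ of every vertex from its root. It then deletes all edges $uv$ with $\lfloor(d(u)+\sigma)/\Delta\rfloor\ne\lfloor(d(v)+\sigma)/\Delta\rfloor$. We always take the first vertex of the component in a fixed order as the root.

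**Lemma 1** ([KPR93]). *There are integers $r,\kappa\ge1$, depending only on $h$, with the following property. After any $r$ successive $\Delta$-chops of a $K_h$-minor-free graph $G$, any two vertices in the same component have distance at most $\kappa\Delta$ in $G$.*

The next lemma combines known decomposition theorems. It is used only in Section 3.3.

**Lemma 2.** *For every $q\ge2$, the vertices of a $K_h$-minor-free graph $G$ can be partitioned into sets $V_1,\dots,V_q$ with the following property. Each $G-V_i$ has a partition into parts of size $O(q^2)$ whose quotient has treewidth at most $h-2$. If $G$ is planar, then these partitions and tree decompositions of the quotients can be computed in $O(qn)$ time.*

*Proof.* By [DHK05], the sets $V_i$ can be chosen so that each $G-V_i$ has treewidth $O(q)$. By [CCD+22, Theorem 18], a $K_h$-minor-free graph of treewidth $O(q)$ has a partition as required.

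A planar graph is a subgraph of a strong product $Q\boxtimes P\boxtimes K_3$, where $Q$ has treewidth at most $3$ and $P$ is a path [DJM+20]. This representation can be found in linear time [BMO22]. Let $V_i$ contain the vertices whose position on $P$ is $i$ modulo $q$. Removing these positions splits $P$ into subpaths. Group the vertices of $G-V_i$ by their subpath and their $Q$-coordinate. The parts have size at most $3q$, and the quotient is a disjoint union of subgraphs of $Q$. A tree decomposition of it of width at most $3$ can be found in linear time [Bod96]. ∎

The last two results are needed only for the applications. The *join* of two partitions is their finest common coarsening.

**Lemma 3** ([BCKN15]). *Given a set $\mathcal P$ of weighted partitions of a $t$-element set, one can compute in $|\mathcal P|2^{O(t)}$ time a subset $\mathcal P'$ of size at most $2^t$ with the following property. For every partition $\Pi$, the best weight of a member whose join with $\Pi$ has a single block is the same in $\mathcal P'$ as in $\mathcal P$.*

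**Lemma 4.** *(a) There are $2^{O(s)}$ non-isomorphic $K_h$-minor-free graphs with at most $s$ vertices* [AFS12]. *(b) If $H$ is $K_h$-minor-free and $L\subseteq V(H)$, then the components of $H-L$ have $O(|L|+1)$ distinct neighborhoods* ([GHO+17], applied after contracting the components).

## 3 The Framework

In this section, we prove Theorem 1. We first construct separators that rarely use any particular vertex. We then use them to compute spread lists of gradings, and we make the length of these lists independent of $n$. Finally, we turn the gradings into covers.

### 3.1 Random Separators

We start by showing that random paths in a minor-free graph collide with constant probability. Variants of this argument appear in [BLR10, BKL+25, LS26].

**Lemma 5.** *Let $G$ be $K_h$-minor-free, let $\mu$ be a probability measure on $V(G)$, and let $\delta>0$. Let $T_1,\dots,T_m$ be rooted trees in $G$, and let $W_i\subseteq V(T_i)$ satisfy $\mu(W_i)\ge\delta$. For $u\in W_i$, let $P_i(u)$ be the vertex set of the path in $T_i$ from the root to $u$. For $u\notin W_i$, let $P_i(u)=\emptyset$.*

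*Let $\bar f(v)=\Pr[v\in P_i(u)]$, where $i\in[m]$ is uniform and $u$ is drawn independently from $\mu$. Then $\|\bar f\|^2\ge\delta^{h^2}/h^4$.*

*Proof.* Assume otherwise. Draw $i_1,\dots,i_h$ uniformly and $u_1,\dots,u_h$ from $\mu$, all independently. Let $P_{\alpha\beta}=P_{i_\alpha}(u_\beta)$. By two applications of Jensen's inequality, the probability that all $h^2$ paths are non-empty is

$$\mathbb E\Big[\mu\Big(\bigcap_\alpha W_{i_\alpha}\Big)^h\Big]\ge\Big(\mathbb E\,\mu\Big(\bigcap_\alpha W_{i_\alpha}\Big)\Big)^h=\Big(\mathbb E_u\big[\Pr_i[u\in W_i]^h\big]\Big)^h\ge\delta^{h^2}.$$

If $\alpha\ne\alpha'$ and $\beta\ne\beta'$, then $P_{\alpha\beta}$ and $P_{\alpha'\beta'}$ are independent. They therefore intersect with probability at most $\|\bar f\|^2$. By the union bound, there is an outcome in which all paths are non-empty and all such pairs are disjoint. Fix this outcome.

Let $X_\alpha$ be the set of vertices that lie on at least two of $P_{\alpha1},\dots,P_{\alpha h}$. This set contains the root of $T_{i_\alpha}$ and is closed under taking ancestors. Hence, it is connected and meets each $P_{\alpha\beta}$ in a prefix. Let $Y_\beta=\bigcup_\alpha(P_{\alpha\beta}\setminus X_\alpha)$.

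For any $\beta$, each vertex of $X_\alpha$ lies on some $P_{\alpha\beta'}$ with $\beta'\ne\beta$. Thus, $X_\alpha\cap P_{\alpha'\beta}=\emptyset$ whenever $\alpha'\ne\alpha$. It follows that $X_\alpha$ is disjoint from all other sets $X_{\alpha'}$ and from all sets $Y_\beta$. It also follows that $u_\beta\notin X_\alpha$.

So each $P_{\alpha\beta}\setminus X_\alpha$ is a non-empty suffix that ends in $u_\beta$. Therefore, $Y_\beta$ is connected and adjacent to every $X_\alpha$.

Finally, let $\beta\ne\beta'$ and suppose that a vertex lies in both $P_{\alpha\beta}\setminus X_\alpha$ and $P_{\alpha'\beta'}\setminus X_{\alpha'}$. Then $\alpha=\alpha'$, so the vertex lies in $X_\alpha$, which is impossible. Hence, the sets $Y_\beta$ are pairwise disjoint. We have found a $K_{h,h}$ minor and thus a $K_h$ minor, a contradiction. ∎

**Lemma 6.** *There is a constant $a\ge1$ with the following property. Given a $K_h$-minor-free graph $G$, a probability measure $\mu$ on $V(G)$, and an integer $\nu\ge2$, one can compute with $\nu^{O(1)}|V(G)|$ operations*

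- *a non-negative vector $z$ on $V(G)$, whose entries are multiples of $1/\nu$, with $\|z\|\le a$, and*
- *a non-empty list $\mathcal S$ of $\nu^{O(1)}$ vertex sets.*

*For each $S\in\mathcal S$, every component of $G-S$ has measure at most $1/48$. Each vertex $v$ lies in at most a $z(v)+1/\nu$ fraction of the members of $\mathcal S$.*

*Proof.* Let $\delta=1/48$ and $\Delta=2r\nu$. We maintain a vector $F$ on $V(G)$, initially zero, and work in rounds.

At the start of a round, set $\ell(v)=1+\lfloor F(v)\rfloor$. Obtain $G_\ell$ by replacing each edge $uv$ by a path with $\ell(u)+\ell(v)$ edges. The $\ell(u)$ edges nearest to $u$ *belong to* $u$, and the others belong to $v$. As a subdivision of $G$, the graph $G_\ell$ is $K_h$-minor-free.

For each $\sigma\in\{0,\dots,\Delta-1\}^r$, apply $r$ successive $\Delta$-chops with these offsets to $G_\ell$. Let $S_\sigma$ contain each $v\in V(G)$ such that $\ell(v)>\Delta$ or some edge belonging to $v$ is deleted.

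Suppose that all edges belonging to $v$ are present before some chop. Their ends are within distance $\ell(v)$ of $v$, so at most $2\ell(v)$ offsets of this chop delete one of them. Hence, the fraction of the sets $S_\sigma$ that contain $v$ is at most $2r\ell(v)/\Delta=\ell(v)/\nu$. This bound is trivial if $\ell(v)>\Delta$.

If all components of all graphs $G-S_\sigma$ have measure at most $\delta$, then we return the sets $S_\sigma$ and $z=\lfloor F\rfloor/\nu$.

Otherwise, the round *fails*, and some $G-S_\sigma$ has a component $W$ with $\mu(W)>\delta$. The vertices of $W$ lie in a single component of the chopped graph. Run a breadth-first search in $G_\ell$ from a vertex of $W$. It yields a rooted tree in $G$ that contains $W$. By Lemma 1, the path $P(u)$ from the root to any $u\in W$ satisfies $\ell(P(u))\le\kappa\Delta$. For the one-vertex path, this holds because $\ell\le\Delta$ on $W$. Define

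$$f(v)=\mu(\{u\in W: v\in P(u)\}),$$

add $f$ to $F$, and start the next round.

It remains to bound the number of rounds. We have $\langle f,\ell\rangle=\sum_{u\in W}\mu(u)\ell(P(u))\le\kappa\Delta$. Since $F\le\ell$ and $f\le1\le\ell$,

$$\|F+f\|^2\le\|F\|^2+3\langle f,\ell\rangle\le\|F\|^2+3\kappa\Delta.$$

After $m$ failed rounds, we thus have $\|F\|^2\le3\kappa\Delta m$. On the other hand, Lemma 5 applies to $\bar f=F/m$ and gives $\|F\|^2\ge m^2\delta^{h^2}/h^4$. Hence, $m=O(\nu)$ and $\|F\|=O(\nu)$, so $\|z\|$ is bounded by a constant $a$.

All lengths are $O(\nu)$, and each round tries $\Delta^r$ offset vectors. This gives the running time. ∎

### 3.2 Computing Gradings

We first compute one grading that is good for given penalties. This is where the doubling of weights is used.

**Lemma 7.** *Let $G$ be $K_h$-minor-free, let $q=2^J$, and let $p(v,j)\ge0$ be given for all $v\in V(G)$ and $j\in[J]$. With $(q\log n)^{O(1)}n$ operations, one can compute a $(q,652a^2)$-grading such that*

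$$\sum_v\sum_{j=1}^{\lambda(v)}2^jp(v,j)\le15\sum_v\sum_{j=1}^Jp(v,j).\tag{1}$$

*Proof.* Let $D=\lfloor\log n\rfloor+1$ and $\nu=12qD$. We describe a recursive procedure $\texttt{grade}(U,B,y)$. Here, $U$ is a non-empty set of vertices without a level, all vertices of $N(U)$ already have a level, and $B$ is the set of non-discarded vertices in $N(U)$. The vector $y$ on $U$ is non-negative. Writing $\omega$ for weights, we maintain the invariants

$$\|y\|\le4a\qquad\text{and}\qquad\omega(B)\le400a^2.\tag{2}$$

The initial call is $\texttt{grade}(V(G),\emptyset,0)$.

> **Algorithm $\texttt{grade}(U,B,y)$**
>
> 1. Let $G'$ be $G[U\cup B]$ without the edges inside $B$. Consider three measures on $U\cup B$: the counting measure on $U$, the measure $y^2$ on $U$, and the measure $\omega$ on $B$. Normalize those that are non-zero, and let $\mu$ be their average.
> 2. Apply Lemma 6 to $(G',\mu,\nu)$ to obtain $z$ and $\mathcal S$. Set $x(v)=y(v)+z(v)$ for $v\in U$.
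> 3. For $v\in U$, let the *tentative level* $\lambda'(v)$ be the least $j\in\{0,\dots,J-1\}$ with $2^{-j}\le x(v)$, or $J$ if there is none. Let $\omega(v)$ be the corresponding weight, and let $g(v)=\sum_{j=1}^{\lambda'(v)}2^jp(v,j)$.
> 4. Choose $S\in\mathcal S$ such that $\omega(S)$ and $g(S\cap U)$ are each at most three times their average over $\mathcal S$.
> 5. Set $\lambda(v)=\lambda'(v)$ for all $v\in S\cap U$. Create a bag that consists of $B$ and the non-discarded vertices of $S$.
> 6. For each component $U'$ of $G[U\setminus S]$, let $B'$ be the set of non-discarded vertices in $N(U')$. Call $\texttt{grade}(U',B',2x|_{U'})$ and make its bag a child of the current bag.

The set in Step 4 exists by Markov's inequality.

*Invariants.* We have $\|x\|\le5a$. The average of $\omega(S)$ over $\mathcal S$ is at most $\sum_v\omega(v)(z(v)+1/\nu)$. On $U$, we have $\omega\le x$, and every non-zero weight is at least $1/\nu$. So $U$ contributes at most

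$$\|x\|\|z\|+\|x\|^2\le30a^2.$$

On $B$, we have $\omega\le1$. So $B$ contributes at most

$$\sqrt{\omega(B)}\,\|z\|+\omega(B)/\nu\le20a^2+34a^2.$$

The chosen set therefore satisfies $\omega(S)\le252a^2$, and the bag has weight at most $652a^2$.

Now consider a call in Step 6. The set $U'\cup(B'\setminus S)$ lies in one component of $G'-S$. It thus carries at most a $1/16$ fraction of each of the three measures. This gives $|U'|\le|U|/16$ as well as

$$\|2x|_{U'}\|\le2\big(\|y\|/4+\|z\|\big)\le4a,\qquad\omega(B')\le\omega(B)/16+\omega(S)\le277a^2.$$

Hence, (2) is maintained, and every vertex lies in $U$ in at most $D$ calls.

*The decomposition.* Every vertex receives its level in exactly one call. If a vertex lies in the bag of any other call, then it lies in the set $B$ of that call and therefore in the parent bag. So the bags that contain it form a subtree.

Next, let $uv$ be an edge between non-discarded vertices. Consider the last call with $u,v\in U$. One of them, say $u$, lies in $S$. Then $u$ lies in $B$ in all later calls with $v\in U$. Thus, both vertices lie in the bag of the call in which $v$ receives its level.

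*Penalties.* The left side of (1) is the sum of $g(S\cap U)$ over all calls. By Step 4, it is at most

$$3\sum_{v}\sum_{j=1}^J2^jp(v,j)\sum_{\substack{\text{calls with }v\in U\\ \text{and }\lambda'(v)\ge j}}\Big(z(v)+\frac1\nu\Big).$$

Fix $v$ and $j$. The calls with $v\in U$ form a path in the recursion tree, and $x(v)$ at least doubles from each of them to the next. If $\lambda'(v)\ge j$, then $z(v)\le x(v)<2^{1-j}$. The terms $z(v)$ in the inner sum therefore add up to at most $4\cdot2^{-j}$. The terms $1/\nu$ add up to at most $D/\nu\le2^{-j}$. This proves (1).

*Running time.* A call takes $\nu^{O(1)}\sum_{v\in U}(1+\deg(v))$ operations, and the sets $U$ at one depth of the recursion are disjoint. All entries of $y$ are multiples of $1/\nu$. Hence, all numbers that do not involve $p$ have $O(\log(qn))$ bits. ∎

We now choose the penalties by the multiplicative weights method (see [AHK12]).

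**Lemma 8.** *Let $G$ be $K_h$-minor-free, let $q=2^J$, and let $M\ge q\log(qn)$ be an integer. A $45$-spread list of exactly $M$ many $(q,652a^2)$-gradings can be computed in $M^{O(1)}n$ time.*

*Proof.* We compute the gradings one after another. Let $L(v,j)$ be $2^j/q$ times the number of gradings so far with $\lambda(v)\ge j$. Let $\Psi=\sum_{v,j}2^{L(v,j)}$. Initially, $\Psi=nJ\le nq$.

We obtain the next grading from Lemma 7 with $p(v,j)=2^{\lceil L(v,j)\rceil}$. Since $2^\xi\le1+\xi$ for $\xi\in[0,1]$, the potential $\Psi$ grows by at most

$$\frac1q\sum_v\sum_{j=1}^{\lambda(v)}2^jp(v,j)\le\frac{15}q\sum_{v,j}p(v,j)\le\frac{30}q\Psi.$$

After $M$ steps, we have

$$L(v,j)\le\log\Psi\le\log(nq)+\frac{30M\log e}{q}\le\frac{45M}{q}.$$

So at most $45\cdot2^{-j}M$ gradings have $\lambda(v)\ge j$. All penalties have $O(M)$ bits, and the running time follows. ∎

### 3.3 Removing the Dependence on $n$

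Lemma 8 already suffices for the last sentence of Theorem 1. For the other claims, we apply it only to graphs with $2^{q^{O(1)}}$ vertices. The first step is to reduce the treedepth, for which we use the iterated layering of Dvořák and Sereni [DS20].

**Lemma 9.** *Let $G$ be $K_h$-minor-free and let $q\ge2$. There is a list of $q^{O(1)}$ vertex sets $X$ such that each vertex lies in at most an $h/q$ fraction of them, and each $G-X$ has an elimination forest of depth $q^{O(1)}$. If $G$ is planar, then the sets and forests can be computed in $q^{O(1)}n$ time.*

*Proof.* We use two standard facts about the breadth-first layers of a connected chordal graph.

(i) If two vertices of one layer are joined by a path whose inner vertices lie in later layers, then they are adjacent. Otherwise, shortest connections through the earlier and through the later layers would form an induced cycle of length at least four.

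(ii) Every clique in a layer other than the first has a common neighbor in an earlier layer. To see this, represent the graph by subtrees of a tree. The union of the subtrees of all earlier vertices is a subtree that meets the subtree of each vertex of the clique. The claim follows from the Helly property.

Fix one of the sets $V_i$ from Lemma 2, and let $m=h-2$. The quotient of $G-V_i$ has a chordal supergraph $Q_0$ with clique number at most $m+1$.

For $j=1,\dots,m$, choose a root in each component of $Q_{j-1}$, and let $d_j$ be the distance from the root in $Q_{j-1}$. Obtain $Q_j$ from $Q_{j-1}$ by keeping only the edges whose ends have equal $d_j$. Each $Q_j$ is chordal. By (ii), its clique number is at most $m+1-j$. In particular, $Q_m$ has no edges.

For $\sigma\in\{0,\dots,q-1\}^m$, let $e_j=(d_j+\sigma_j)\bmod q$. Let $X$ consist of $V_i$ and all parts for which some $e_j$ is zero. Over all choices of $i$ and $\sigma$, a vertex lies in at most an $(m+1)/q$ fraction of these sets.

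Let $W$ be a set of remaining parts that is connected in $Q_{j-1}$. The values of $d_j$ on $W$ form an interval. Since $e_j$ avoids zero, it increases with $d_j$ on this interval. By (i), the members of $W$ that minimize $e_j$ form a connected set in $Q_j$. By induction, every set of remaining parts that is connected in $Q_0$ has a unique member with the lexicographically smallest vector $(e_1,\dots,e_m)$.

Label each vertex of $G-X$ by the vector of its part, followed by its index within the part. There are $d=q^{O(1)}$ labels, and every connected subgraph of $G-X$ has a unique vertex with the smallest label. In each component, make this vertex the root, delete it, and recurse. Labels strictly increase along root-leaf paths. We thus get an elimination forest of depth at most $d$ in $O(dn)$ time. ∎

**Lemma 10.** *There is an integer $C\ge1$ such that, for every $q=2^J$, every $K_h$-minor-free graph has a $C$-spread list of $q^{O(1)}$ many $(q,C)$-gradings. For planar graphs, the list can be computed in $q^{O(1)}n$ time.*

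*Proof.* First, let $G$ be a $K_h$-minor-free graph with an elimination forest of depth $d=q^{O(1)}$. Let $D_u$ consist of $u$ and its descendants. The set $B_u=N(D_u)$ contains only proper ancestors of $u$.

Call $u$ a *leader* if it is a root or if its parent has at least $h$ children $u'$ with $B_{u'}=B_u$. Every leader satisfies $|B_u|<h$, as otherwise the sets $D_{u'}$ and the vertices of $B_u$ would give a $K_{h,h}$ minor.

For a leader $u$, let $R_u$ contain $u$ and all non-leaders whose nearest leader ancestor is $u$. These sets partition $V(G)$. Each vertex has fewer than $h2^d$ children that are not leaders, so $|R_u|\le(h2^d)^d$.

Obtain $G_u$ from $G[R_u]$ by turning $B_{u'}\cap R_u$ into a clique for every leader $u'$ whose parent lies in $R_u$. We claim that $G_u$ is a minor of $G$. The sets $D_{u'}$ of these leaders are connected, pairwise disjoint, and disjoint from $R_u$. They come in groups of at least $h$ sets with a common neighborhood of size less than $h$. Contracting a different set of the group into each of its neighbors in $R_u$ creates the required clique.

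Apply Lemma 8 to every $G_u$ with the same value

$$M=\big\lceil q\log\big(q(h2^d)^d\big)\big\rceil=q^{O(1)}.$$

(If $G_u$ is a single vertex, give it level $0$ in all $M$ gradings.) For each $i\in[M]$, the $i$th gradings of the graphs $G_u$ together assign a level to every vertex of $G$.

We combine their tree decompositions as follows. Add the non-discarded vertices of $B_u$ to every bag for $G_u$. This increases the weight of a bag by less than $h$. Every edge of $G$ joins a vertex of some $R_u$ to an ancestor, which lies in $R_u\cup B_u$. So all edges between non-discarded vertices are covered.

If $u'$ is a leader whose parent lies in $R_u$, then $B_{u'}\subseteq R_u\cup B_u$, and $B_{u'}\cap R_u$ is a clique in $G_u$. Hence, some bag for $G_u$ contains all non-discarded vertices of $B_{u'}$. One can take the deepest of the topmost bags of the non-discarded clique vertices, or any bag if there are none. Attach the decomposition for $G_{u'}$ to this bag. The bags that contain any given vertex then form a subtree. The decompositions for different roots are joined arbitrarily.

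This gives a $45$-spread list of $M$ many $(q,652a^2+h)$-gradings of $G$. The sets $B_u$ can be computed bottom-up as $d$-bit vectors and grouped by radix sort. So the construction takes $q^{O(1)}n$ time.

For an arbitrary $K_h$-minor-free graph $G$, apply this construction to $G-X$ for every set $X$ from Lemma 9, with a common value of $d$. Give level $J$ to the vertices of $X$, and concatenate the lists. The fraction of gradings with $\lambda(v)\ge j$ is at most $h/q+45\cdot2^{-j}\le(h+45)2^{-j}$. Any integer $C\ge652a^2+h$ therefore works. ∎

### 3.4 Main Algorithm

*Proof of Theorem 1.* Let $C$ be the constant from Lemma 10. Let $q=2^J$ be the smallest power of two with $q\ge8Ck$. Take a $C$-spread list of $(q,C)$-gradings with level functions $\lambda_1,\dots,\lambda_M$. For the existence claim and for planar graphs, we use Lemma 10, so $M=k^{O(1)}$. For the general algorithm, we use Lemma 8 with $M=\lceil q\log(qn)\rceil$. Define

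$$s=\lceil\log t\rceil,\qquad m=k/2^s,\qquad b=\lceil4^s/k\rceil,\qquad\theta=\lceil4Cm\rceil.$$

Since $\sqrt k\le t\le k$, we have $s<J$, $1/2<m\le k/t$, $b=O(t^2/k)$, and $\theta=O(k/t)$.

*Colors.* Fix the $i$th grading, and let $s<j<J$. A bag contains at most $C2^j$ vertices of level $j$. We can therefore give each vertex of level $j$ a number in $[C2^j]$ such that the numbers of these vertices are distinct within each bag. This is done greedily from the root down, numbering each vertex in its topmost bag.

A vertex of level $j$ with number $\xi$ gets the **color** $(j,\lceil\xi/b\rceil)$. The **price** of this color is $j-s$. Each bag contains at most $b$ vertices of each color. For $\ell\ge1$, the number of colors with price $\ell$ is at most

$$\lceil C2^{s+\ell}/b\rceil\le\lceil C2^\ell m\rceil\le2C2^\ell m.$$

A set $\Gamma$ of colors is **cheap** if its total price is at most $\theta$. Let $A_{i,\Gamma}$ consist of all vertices of level at most $s$ and all vertices with a color in $\Gamma$. The list $\mathcal A$ consists of the sets $A_{i,\Gamma}$ for all $i\in[M]$ and all cheap sets $\Gamma$.

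*Treewidth.* A bag has at most $C2^s$ vertices of level at most $s$, and a cheap set has at most $\theta$ colors. Restricting the tree decomposition to $A_{i,\Gamma}$ therefore leaves bags of size at most $C2^s+\theta b=O(t)$.

*Length.* For each grading, the number of cheap sets is at most

$$\sum_\Gamma4^{\theta-\operatorname{price}(\Gamma)}=4^\theta\prod_{\text{colors }\chi}\big(1+4^{-\operatorname{price}(\chi)}\big)\le4^\theta\exp\Big(\sum_{\ell\ge1}2Cm2^{-\ell}\Big)=2^{O(k/t)}.$$

Subsets of cheap sets are cheap, so backtracking enumerates them with $k^{O(1)}$ time per set. Each $A_{i,\Gamma}$ and its decomposition can then be written down in $k^{O(1)}n$ time. This gives the claimed lengths and running times.

*Covering.* Let $\pi_i(v)=\theta+1$ if $v$ is discarded in the $i$th grading, and let $\pi_i(v)=\max(0,\lambda_i(v)-s)$ otherwise. Let $Z$ be a set of at most $k$ vertices. Since the list is $C$-spread,

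$$\frac1M\sum_{i=1}^M\pi_i(Z)\le k\sum_{j>s}C2^{-j}+\frac{kC(\theta+1)}q\le Cm+\frac{\theta+1}8\le\frac\theta2.\tag{3}$$

Hence, $\pi_i(Z)\le\theta$ for at least half of the indices $i$. For each such index, $Z$ has no discarded vertex, and the set $\Gamma$ of colors that appear on $Z$ is cheap. So $Z\subseteq A_{i,\Gamma}$. Each grading contributes $2^{O(k/t)}$ members, so $Z$ lies in a $2^{-O(k/t)}$ fraction of $\mathcal A$. ∎

We close this section with the matching lower bounds. A square grid with at most $k$ vertices must be covered as a whole, so treewidth $\Omega(\sqrt k)$ is necessary. The exponent in the length of the list is also optimal.

**Proposition 1.** *Let $G$ be the $2t\times2t$ grid. Suppose that every set of at most $k$ vertices lies in a member of $\mathcal A$, and that every member induces a graph of treewidth at most $t$. Then $|\mathcal A|\ge e^{k/(4t)}$.*

*Proof.* The grid has treewidth $2t$, and deleting a vertex lowers the treewidth by at most one. So every member of $\mathcal A$ misses at least $t$ of the $4t^2$ vertices. Draw $k$ vertices uniformly and independently. A fixed member contains all of them with probability at most $(1-1/(4t))^k\le e^{-k/(4t)}$, but some member always does. ∎

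## 4 Applications

We now fix $t=\lceil\sqrt k\rceil$ and prove Theorems 2 and 3. For optimization problems, the recipe is to solve the problem inside each member of $\mathcal A$ and to return the best answer.

**Corollary 1.** *Consider an optimization problem whose solutions are subgraphs of $G$ with at most $k$ vertices. Suppose that, given $A\subseteq V(G)$ and a tree decomposition of $G[A]$ of width $O(\sqrt k)$, the best solution inside $A$ can be found in $\gamma(k)n^\rho$ time, where $\rho\ge1$. Then the problem can be solved in $2^{O(\sqrt k)}\gamma(k)n^\rho$ time on planar graphs and in $2^{O(\sqrt k)}\gamma(k)n^\rho\log^{O(1)}n$ time on $K_h$-minor-free graphs.*

For comparison, the framework theorem of [BFG26] has overhead $2^{\tilde O(\sqrt k)}$ and polynomial factor $n^{\max(2.49,\rho+\varepsilon)}$.

The two dynamic programs below use known techniques. We include them to verify that the time is linear in $n$ for all of our problems.

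### 4.1 Constrained Subgraphs

**Lemma 11.** *On a $K_h$-minor-free graph with a given tree decomposition of width $O(\sqrt k)$, Constrained $k$-Subgraph can be solved in $2^{O(\sqrt k)}n$ time.*

*Proof.* First assume that neither connectivity nor acyclicity is required. A state at a node of a nice tree decomposition records the set $P$ of chosen vertices in the bag, their in- and out-degrees truncated at $2$, and the cost of the chosen vertices that have been forgotten. For each of these $2^{O(\sqrt k)}$ states, we store the best weight of a partial solution.

An introduced vertex may be chosen or skipped. An introduced arc with both ends in $P$ may be chosen, and it must be chosen if the solution is to be induced. When a chosen vertex is forgotten, we check its degrees against $\Lambda$ and add its cost and weight. At a join node, we combine states with the same set $P$ by adding degrees, costs, and weights.

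For the other two properties, we follow [BCKN15]. Add a new vertex $v_0$ to every bag and join it to all vertices by auxiliary edges. These edges have weight zero, do not count towards degrees, and are always optional. We require that $F$, $v_0$, and the chosen auxiliary edges together form a connected graph. This is possible with exactly one auxiliary edge if and only if $F$ is connected. It is possible with exactly $|V(F)|$ edges in total if and only if $F$ is acyclic.

We therefore add the numbers of chosen vertices, arcs, and auxiliary edges to the state. Each of them is $O(k)$. For every state, we store weighted partitions of $P\cup\{v_0\}$ that describe the components of the partial solutions. Choosing an edge merges the blocks of its ends, and a join node takes joins of partitions. A partial solution is rejected if the last vertex of a block is forgotten.

After each node, we apply Lemma 3 to the partitions of each state. For a fixed state and a fixed completion, feasibility depends on the partial solution only through whether the join of the two partitions has one block. So an optimal solution survives each reduction. Every node takes $2^{O(\sqrt k)}$ time. ∎

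We now derive the first item of Theorem 2. Undirected inputs are oriented arbitrarily, and costs are $1$ unless specified. Minimization is handled by negating weights, and a bound of "at most $k$" by trying all smaller values.

In $k$-Subgraph Scoring, we look for a set $S$ of cost exactly $k$ that maximizes

$$\alpha_1w(E(S,S))+\alpha_2w(E(S,V\setminus S))+\alpha_3w(E(V\setminus S,S))+\beta w(S),$$

where $E(S,T)$ is the set of arcs from $S$ to $T$. Before restricting to any member of $\mathcal A$, define for vertices $v$ and arcs $e$

$$w'(v)=\beta w(v)+\alpha_2w(E(\{v\},V))+\alpha_3w(E(V,\{v\})),\qquad w'(e)=(\alpha_1-\alpha_2-\alpha_3)w(e).$$

The score of $S$ equals the $w'$-weight of $G[S]$. So this is the induced case with no degree restriction. With $\beta=0$, it includes Densest $k$-Subgraph for $(\alpha_1,\alpha_2,\alpha_3)=(1,0,0)$, Weighted Partial Vertex Cover for $(1,1,1)$, and Maximum $(k,n-k)$-Cut for $(0,1,1)$. The remaining problems are obtained as follows.

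| solution | properties | $\Lambda$ |
|---|---|---|
| independent set | induced | $\{(0,0)\}$ |
| matching | none | $\{(0,1),(1,0)\}$ |
| induced matching | induced | $\{(0,1),(1,0)\}$ |
| induced forest | induced, acyclic | $\{0,1,2\}^2$ |
| directed path | connected, acyclic | $\{0,1\}^2$ |
| directed cycle | connected | $\{(1,1)\}$ |

Corollary 1 and Lemma 11 give the claimed running times.

### 4.2 Rooted Minors

The next algorithm identifies isomorphic small components of the pattern. This idea is due to Bodlaender, Nederlof, and van der Zanden [BNZ16] and is also used in [Ned20, BFG26].

**Lemma 12.** *On a $K_h$-minor-free graph with a given tree decomposition of width $O(\sqrt k)$, Optimal Model can be solved in $2^{O(k/\log k)}n$ time. The time is $2^{O(\sqrt k\log k)}n$ if every node of $H$ has a root, or if $H$ is connected and has bounded degree.*

*Proof.* We may assume that $H$ is $K_h$-minor-free and has at most $k$ nodes and $O(k)$ edges. We may also assume that the root sets are disjoint and contain at most $k$ vertices in total. Otherwise, there is no model.

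*Partial models.* Consider a bag of a nice tree decomposition. A *partial model* consists of a subgraph of the processed part of the graph with at most $k$ vertices, a spanning forest of this subgraph, and a label from $V(H)$ for each tree. Its edges outside the forest are *kept*. A tree is *open* if it meets the bag and *closed* otherwise. We require the following.

- Every processed root is chosen and has the correct label.
- The number of kept edges between two labels, possibly equal, is at most their multiplicity in $H$.
- A closed tree is the only tree with its label and contains all roots of that label. Its kept edges correspond exactly to the edges of $H$ at that label.

The *state* records the number of chosen vertices, the set $P$ of chosen vertices in the bag, the partition of $P$ by trees, and the labels on $P$. Let $L$ be the set of these labels. The state also records the number of kept edges between any two, possibly equal, labels in $L$, and the set $X$ of labels of closed trees. By the third requirement, $X$ is a union of components of $H-L$. We store the best weight for each state.

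*Transitions.* An introduced vertex is skipped or becomes a new tree with a label outside $X$, subject to the first requirement.

An introduced edge with both ends in $P$ can be kept if the multiplicity allows it. It can be added to the forest if its ends lie in different trees with the same label. It can be omitted unless the model must be induced.

Suppose that we forget the last vertex in the bag of a tree with label $u$. We check that no other vertex of $P$ has label $u$ and that all roots of $u$ have been processed. We also check that all neighbors of $u$ in $H$ lie in $L\cup X$ and that all edge counts at $u$ have reached their multiplicities. The edges between $u$ and $X$ are already complete by the third requirement. We then move $u$ to $X$.

At a join, the two states must agree on $P$ and its labels, and their sets $X$ must be disjoint. The union of the two forests must be acyclic. Since they are edge-disjoint, this can be read off the two partitions. We add all counts and weights, counting $P$ only once, and reject the result if a count exceeds its bound.

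These transitions generate exactly the partial models. At the root bag, the models of $H$ are the partial models with $X=V(H)$.

*Number of states.* We have $|L|=O(\sqrt k)$, and $H[L]$ has $O(\sqrt k)$ adjacent pairs. So there are $k^{O(\sqrt k)}$ choices for everything except $X$.

If a component of $H-L$ has a root, then it lies in $X$ exactly if this root has been processed. Thus, $X$ is determined if every node has a root. If $H$ is connected and has bounded degree, then $H-L$ has $O(\sqrt k)$ components. This proves the two special cases.

In general, fix a small constant $\varepsilon>0$. Call a component of $H-L$ *small* if it has no roots, fewer than $h$ neighbors in $L$, and at most $\varepsilon\log k$ incident edges. Only $O(k/\log k)$ components have more incident edges than that. Fewer than $h$ components share any neighborhood of size at least $h$. So by Lemma 4(b), only $O(\sqrt k)$ components have such a neighborhood. Hence, there are $2^{O(k/\log k)}$ choices for the part of $X$ outside the small components.

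Two small components have the same *type* if an automorphism of $H$ exchanges them and fixes all other nodes. A type is specified by its neighborhood in $L$, its underlying simple graph, the positions of its loops and of its edges to $L$, and the multiplicities. There are $O(\sqrt k)$ neighborhoods by Lemma 4(b). There are $2^{O(\varepsilon\log k+1)}$ choices for the other data, by Lemma 4(a) and because the multiplicities sum to at most $\varepsilon\log k$. For small enough $\varepsilon$, there are therefore $O(k^{3/4})$ types. They can be identified by brute force in $k^{O(\log\log k)}$ time.

Exchanging two components of the same type maps partial models to partial models of the same weight, and it changes only the entry $X$ of the state. It thus suffices to record how many components of each type lie in $X$. This leaves $(k+1)^{O(k^{3/4})}$ possibilities.

To compute a table entry, we fix one set $X$ with the given counts and look up its predecessors under the transitions above. At a join, it suffices to try one split of $X$ for each pair of entries of the children. Each bag therefore takes $2^{O(k/\log k)}$ time. ∎

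We apply Corollary 1, skipping every member of $\mathcal A$ that misses a root. The remaining problems of Theorem 2 arise as follows.

- In Minimum-Weight Rooted Simple Minor, edge weights are positive. So a lightest subgraph that contains $H$ as a rooted minor can be taken to be a model.
- Steiner Partition is the special case in which $H$ has no edges and the root sets are the terminal sets. Here, every node has a root.
- Maximum-Weight Rooted Parallel Induced Minor asks for a heaviest induced model. As in the algorithm of [BFG26], the chosen induced subgraph is itself the model.
- The two subgraph isomorphism problems are the case $k=|V(H)|$ without roots.

This completes the proof of Theorem 2. ∎

### 4.3 Counting

To count solutions, we assign each of them to exactly one member of $\mathcal A$. Taking the first suitable grading would force the dynamic program to track all earlier gradings. We instead select a grading by binary search.

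*Proof of Theorem 3.* We count the feasible subgraphs of any instance of Constrained $k$-Subgraph that requires neither connectivity nor acyclicity. We use the notation from the proof of Theorem 1.

For a set $Z$ of at most $k$ vertices, define an index $i(Z)$ as follows. Start with the interval $[M]$. Split the current interval into two halves whose sizes differ by at most one. Move to the half on which $\pi_i(Z)$ has the smaller average, preferring the left half in a tie. Stop when a single index $i(Z)$ remains.

The average never increases, so (3) gives $\pi_{i(Z)}(Z)\le\theta$. Let $\Gamma(Z)$ be the set of colors on $Z$ in this grading. Then $\Gamma(Z)$ is cheap and $Z\subseteq A_{i(Z),\Gamma(Z)}$.

For each $i$ and each cheap set $\Gamma$, we count the solutions inside $A_{i,\Gamma}$ whose vertex set $Z$ satisfies $i(Z)=i$ and $\Gamma(Z)=\Gamma$. The sum of these numbers is the answer.

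The first dynamic program in Lemma 11 generates each solution exactly once, so it can count solutions instead of optimizing. We extend its states by two pieces of information about the chosen vertices that have been forgotten.

- We store the set of their colors. This has at most $2^\theta$ values.
- For both halves $I$ in each step of the search that leads to $i$, we store the sum of $\sum_{i'\in I}\pi_{i'}(v)$ over these vertices $v$. These are $O(\log M)$ integers between $0$ and $Mk(\theta+1)$.

At the root, this information decides whether $i(Z)=i$ and $\Gamma(Z)=\Gamma$. The running time grows by a factor of $2^{O(\sqrt k)}(Mk)^{O(\log M)}$.

For planar graphs, $M=k^{O(1)}$, so the second factor is $2^{O(\log^2k)}$. In general, $M=O(k\log(kn))$, so it is $2^{O(\log^2k)}n^{o(1)}$. All counts have $O(k\log n)$ bits, so each arithmetic operation takes $k^{O(1)}$ time. ∎

## 5 Conclusion

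We showed that all $k$-vertex sets of a minor-free graph can be covered by $2^{O(\sqrt k)}$ induced subgraphs of treewidth $O(\sqrt k)$, and that both bounds are optimal. On planar graphs, the cover can be computed deterministically in time linear in $n$. Weighted, directed, and disconnected problems thereby reduce to ordinary dynamic programming on tree decompositions. Two questions remain.

For general excluded minors, our running time is not linear. The only missing ingredient is an algorithm for Lemma 2 that runs in $q^{O(1)}n$ time.

> Can the cover be computed in $2^{O(\sqrt k)}n$ time for every fixed excluded minor?

For $K_{3,h}$-minor-free graphs, [MPP26] also control the neighborhood of the solution, which is needed for domination problems. Our results do not include this extension.

> Does every apex-minor-free graph have $2^{O(\sqrt k)}$ induced subgraphs of treewidth $O(\sqrt k)$ such that the closed neighborhood of every $k$-vertex set lies in one of them?
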